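\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{situ}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\RV}{RV}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}

\title[The exceptional primes of Ax and Kochen]
{Initial Forms, Resultants, and the\\ Exceptional Primes of Ax and Kochen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\addtocounter{section}{-1}

\section{INTRODUCTION}

\subsection{Statement}
Call a prime $p$ {\bf exceptional} for a sentence in the language of valued
fields if the sentence holds in exactly one of $\Q_p$ and $\F_p((t))$. By the
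theorem of Ax--Kochen \cite{AK} and Ershov \cite{E}, every sentence has finitely
many exceptional primes. We determine how large this finite set can be:

\begin{thm}\label{sharp}
Let $E(\ell)$ be the maximum, over all sentences of length at most $\ell$, of
the product of the exceptional primes. There is a constant $c>0$ such that
$$2^{2^{2^{c\ell}}}\ \le\ E(\ell)\ \le\ 2^{2^{2^{3\ell}}}$$
for all large $\ell$. The upper bound holds for every $\ell\ge 8$.
\end{thm}

The upper bound comes from a finer statement, in which quantifiers over the
residue field and the value group are not counted at all. The terms used are
explained in \ref{terminology}.

\begin{thm}\label{main}
Let $P\subset\Z[x_1,\ldots,x_n]$ consist of at most $s$ polynomials of degree at
most $d$ and norm at most $2^h$, where $d\ge2$ and $h\ge1$. There is a positive
integer $M$ with
$$\log_2M\ \le\ h\,(s+1)^{2^n}\,2^{\,3\cdot4^n(\log_22d)^2}$$
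such that the following holds for any two matched henselian fields $K$ and $L$
in whose valuation rings $M$ is a unit.
\begin{enumerate}
\item[\bf a.] A sentence built on $P$ holds in $K$ if and only if it holds in
$L$.
\item[\bf b.] If $K$ and $L$ are local fields, a formula built on $P$ with free
field variables $x_1,\ldots,x_m$, and with corresponding values of its other
free variables, defines subsets of $K^m$ and $L^m$ of the same measure.
\end{enumerate}
\end{thm}

The classical application is to Artin's conjecture on $p$-adic forms.

\begin{cor}\label{artin}
Let $d\ge2$, and let $K$ be a finite extension of $\Q_p$, where
$$p>2^{2^{2^{(10d)^d}}}.$$
Then every form of degree $d$ over $K$ in more than $d^2$ variables has a
nontrivial zero.
\end{cor}

\begin{rem}
Cohen \cite{C} gave a primitive recursive bound for the exceptional primes. The
best explicit bound known to us is that of Brown \cite{Br}, a tower of at least
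five exponentials in the length of the sentence. For Artin's conjecture it is a
tower of five $2$'s topped by a quantity larger than $d^{4d}$; see \cite{HB} for
a discussion. We remove at least two exponentials from both bounds, and Theorem
\ref{sharp} says that for the product of the exceptional primes no further one
can be removed.
\end{rem}

\begin{rem}
Apart from the estimate for $M$, Theorem \ref{main} is known: see Pas \cite{P}
and Basarab \cite{Ba} for {\bf a}, and \cite{P} and Cluckers--Loeser \cite{CL}
for {\bf b}. Denef \cite{D} has given a geometric proof of the
Ax--Kochen--Ershov theorem. The lower bound in Theorem \ref{sharp} is an easy
use of the abbreviation device found in Fischer--Rabin \cite{FR}. What is new
here is the upper bound.
\end{rem}

\subsection{Structure of the proof}
\begin{enumerate}
\item[\bf 1.] As in Collins' method for the real field \cite{Col}, we project
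along one coordinate at a time. The task is to control the fibers by
polynomials on the base which are neither too large nor too many.
\item[\bf 2.] On a fiber, a rational point is described by its position relative
to a rational root of some derivative. This idea is Cohen's \cite{C}; see also
\cite{P} and \cite{F}.
\item[\bf 3.] A root is identified by the initial forms of the derivatives at
that root, as real roots are identified by signs in Thom's lemma \cite{CR}.
These initial forms also tell whether the root is rational.
\item[\bf 4.] We read the initial forms at all roots simultaneously from
resultants, with no recursion on the degree. Thus a projection replaces the
degree $D$ by $2D^2$. Only about $\log_2D$ functions need to be examined at a
time, as in the sign determination algorithms descending from \cite{BKR}, and
this keeps the number of resultants small.
\end{enumerate}

\subsection{What we do not show}
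\subsubsection{The largest exceptional prime}\label{largest}
Theorem \ref{sharp} is sharp for the product of the exceptional primes, up to
the constant in the top exponent. For the largest of them we obtain a triply
exponential upper bound, but only a doubly exponential lower bound. Remark
\ref{fermat} relates this gap to the prime factors of Fermat numbers.

\subsubsection{The true bound in Artin's conjecture}
We have no reason to think that Corollary \ref{artin} is close to the truth, and
we do not settle that question. In degrees $2,3,5,7$ and $11$ special arguments
give far better bounds, see \cite{HB}.

\subsection{Terminology}\label{terminology}
The {\bf degree} of a polynomial is its total degree. The {\bf norm} of an
integer polynomial is the sum of the absolute values of its coefficients; it is
submultiplicative.

Valuations are nontrivial, of arbitrary rank, and denoted by $v$. If $K$ is
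henselian we extend $v$ to an algebraic closure $\Kb$; the extension is
invariant under $\Aut(\Kb/K)$. On a local field we use the Haar measure giving
the valuation ring measure $1$.

The {\bf graded ring} of a valued field is
$$\gr K=\bigoplus_\gamma\ \{v\ge\gamma\}/\{v>\gamma\}.$$
Its part of degree $0$ is the residue field. We write $\RV(K)$ for the set of
homogeneous elements. The {\bf initial form} $\rv(z)\in\RV(K)$ of $z\ne0$ is its
class in degree $v(z)$, and $\rv(0)=0$. The map $\rv$ is multiplicative and
surjective. For sums, the definition gives:
\begin{itemize}
\item[$(*)$] Let $z_i$ be finitely many elements, not all zero, and let
$\gamma=\min v(z_i)$. Then $\sum_{v(z_i)=\gamma}\rv(z_i)$ is nonzero if and only
if $v(\sum z_i)=\gamma$, in which case it equals $\rv(\sum z_i)$.
\end{itemize}

We regard $\RV(K)$ as a first order structure, with its multiplication, its
partial addition, the comparison of degrees, and any further relations the
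reader wishes. Two valued fields are {\bf matched} if we are given a ring
isomorphism $\gr K\cong\gr L$ which respects the gradings, through an ordered
isomorphism of the value groups, and induces an isomorphism of structures
$\RV(K)\cong\RV(L)$. We then identify these two structures and call them $\RV$.
For example, a finite extension of $\Q_p$ with residue field $\F_q$ and a chosen
uniformizer is matched with $\F_q((t))$, since both graded rings are
$\F_q[t,t^{-1}]$.

Let $P\subset\Z[x_1,\ldots,x_n]$. A formula is {\bf built on $P$} if it is in
prenex form, its free field variables are $x_1,\ldots,x_m$ for some $m$, the
variables $x_{m+1},\ldots,x_n$ are quantified in this order, and its
quantifier-free part is a formula of the structure $\RV$ in variables of that
sort and terms $\rv(f)$ with $f\in P$. Quantifiers over $\RV$ may be inserted
anywhere in the prefix.

The {\bf language of valued fields} consists of $0,1,+,-,\cdot,=$ and the
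relation $v(x)\le v(y)$, with connectives $\neg,\wedge,\vee,\to$. The
{\bf length} of a sentence is its number of symbols, each variable counting as
one. Since $f=0$ and $v(f)\le v(g)$ are conditions on $\rv(f)$ and $\rv(g)$,
such a sentence is equivalent to one built on the polynomials occurring in it.

Finally, if $K$ and $L$ are matched, points $a\in K^n$ and $b\in L^n$
{\bf agree on $P$} if $\rv f(a)=\rv f(b)$ for all $f\in P$.

For Corollary \ref{artin} we need the following result.

\begin{thm}[Lang \cite{L}]\label{lang}
Every form of degree $d$ over $\F_q((t))$ in more than $d^2$ variables has a
nontrivial zero.
\end{thm}

\section{The proof}

\subsection{Reduction steps}\label{reduction}
Most of the argument takes place in the following setting.

\begin{situ}\label{situation}
We are given an integer $D\ge2$, and matched henselian fields $K$ and $L$ in
whose valuation rings $D!$ is a unit.
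\end{situ}

We first reduce Theorem \ref{main}\,{\bf a} to a statement about a single
projection.

\begin{prp}\label{projection}
Let $P\subset\Z[x_1,\ldots,x_j]$ consist of at most $s$ polynomials of degree at
most $D$ and norm at most $2^h$, where $D\ge2$ and $h\ge1$. Put
$k=\lfloor\log_2D\rfloor+1$. There is a finite set
$P'\subset\Z[x_1,\ldots,x_{j-1}]$ such that
\begin{enumerate}
\item[\bf i.] its members have degree at most $2D^2$ and norm at most
$2^{2D(h+D^2)}$;
\item[\bf ii.] $\#P'+1\le(s+1)^2(D+1)^{2k+3}$; and
\item[\bf iii.] in Situation \ref{situation}, if $a\in K^{j-1}$ and
$b\in L^{j-1}$ agree on $P'$, then for every $\xi\in K$ there is $\eta\in L$
such that $(a,\xi)$ and $(b,\eta)$ agree on $P$.
\end{enumerate}
\end{prp}

Assume this for now, and let $P$ be as in Theorem \ref{main}. Set $D_0=d$ and
$D_{i+1}=2D_i^2$. Starting from $P_n=P$, define $P_{n-i-1}=(P_{n-i})'$, using
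the degree bound $D_i$. We arrive at a finite set $P_0\subset\Z$, and we put
$$M=D_n!\prod_{c\in P_0,\ c\ne0}|c|.$$

\subsubsection{The size of $M$}
Let $\lambda_i=\log_2(2D_i)=2^i\log_2(2d)\ge2$, and let
$\sigma_i=\log_2(\#P_{n-i}+1)$. At the $i$-th step both $k$ and $\log_2(D_i+1)$
are at most $\lambda_i$, so {\bf ii} gives
$$\sigma_{i+1}\le2\sigma_i+(2\lambda_i+3)\lambda_i\le2\sigma_i+4\lambda_i^2.$$
As $\lambda_{i+1}^2=4\lambda_i^2$, induction yields
$\sigma_i\le2^i\log_2(s+1)+2\lambda_i^2$.

Similarly the members of $P_{n-i}$ have norm at most $2^{h(2D_i)^2}$. Indeed,
this holds for $i=0$, and it propagates by {\bf i} because
$$2D_i\big(4hD_i^2+D_i^2\big)\le16hD_i^4=h(2D_{i+1})^2.$$
Since $\log_2D_n!\le D_n^2$, we obtain
$$\log_2M\le2^{\sigma_n}h\,(2D_n)^2
\le h\,(s+1)^{2^n}2^{2\lambda_n^2+2\lambda_n}
\le h\,(s+1)^{2^n}2^{3\lambda_n^2},$$
which is the bound in Theorem \ref{main}.

\subsubsection{Transfer of formulas}\label{transfer}
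Let $K$ and $L$ be as in Theorem \ref{main}. We are then in Situation
\ref{situation} for every $D_i$. We claim:

{\it If $\psi$ is built on $P$ with free field variables $x_1,\ldots,x_m$, and
$a\in K^m$, $b\in L^m$ agree on $P_m$, then $\psi(a,r)$ and $\psi(b,r)$ have the
same truth value, for all values $r$ of the free $\RV$-variables.}

We use induction on the number of quantifiers. If there are none, then $m=n$ and
the claim is immediate. A quantifier over $\RV$ ranges over the same set on both
sides. A quantifier over $x_{m+1}$ is handled by {\bf iii}, and by {\bf iii} with
$K$ and $L$ interchanged. This proves the claim.

A nonzero $c\in P_0$ is a unit in both valuation rings, so on both sides $\rv(c)$
is the image of $c$ in the residue field. Hence the empty tuples agree on $P_0$,
and the case $m=0$ of the claim is Theorem \ref{main}\,{\bf a}.

\subsection{Roots and derivatives}
Here $K$ and $D$ are as in Situation \ref{situation}. An element of $\Kb$ of
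degree at most $D$ over $K$ is separable, so it lies in $K$ as soon as it is
fixed by $\Aut(\Kb/K)$.

\begin{lem}\label{ball}
Let $f\in\Kb[x]$ be nonzero of degree at most $D$. Let $y,\delta\in\Kb$ with
$\delta\ne0$, and suppose that the ball $B=\{z:v(z-y)\ge v(\delta)\}$ contains
exactly $m\ge1$ roots of $f$, counted with multiplicity. Then $f^{(m-1)}$ has
exactly one root in $B$, and
$$\rv f^{(m-1)}(y)\ne\rv f^{(m-1)}(y+\delta).$$
\end{lem}

\begin{proof}
Choose $c$ so that $F(T)=cf(y+\delta T)$ has integral coefficients and nonzero
reduction. For such a polynomial the degree of the reduction is the number of
integral roots, which here is $m$. As $m!$ is a unit, the reduction of
$$F^{(m-1)}(T)=c\,\delta^{m-1}f^{(m-1)}(y+\delta T)$$
has degree exactly $1$. Hence $F^{(m-1)}$ has exactly one integral root. Its
values at $0$ and $1$ are integral with different residues, so their initial
forms are different.
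\end{proof}

\begin{lem}\label{thom}
Let $f\in K[x]$ be nonzero of degree at most $D$. A root $\alpha\in\Kb$ of $f$ is
determined, among the roots of $f$, by the vector
$$\big(\rv f^{(1)}(\alpha),\ldots,\rv f^{(D)}(\alpha)\big).$$
If all entries of this vector lie in $\RV(K)$, then $\alpha\in K$.
\end{lem}

\begin{proof}
Given another root $\alpha'$, apply Lemma \ref{ball} with $y=\alpha$ and
$\delta=\alpha'-\alpha$; here $m\ge2$. This proves the first assertion. The group
$\Aut(\Kb/K)$ acts on $\RV(\Kb)$ and fixes $\RV(K)$. So under the hypothesis of
the second assertion every conjugate of $\alpha$ has the same vector, and
therefore equals $\alpha$.
\end{proof}

\begin{lem}\label{nearest}
Let $\mathcal F\subset K[x]$ be a finite set of polynomials of degree at most
$D$, containing $x$, such that $\mathcal F\cup\{0\}$ is closed under
differentiation. For every $\xi\in K$ there is a root $\alpha\in K$ of a nonzero
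member of $\mathcal F$ such that
$$v(g(\xi))=\min_{0\le i\le D}\
v\Big(\frac{g^{(i)}(\alpha)}{i!}\,(\xi-\alpha)^i\Big)
\qquad\text{for all }g\in\mathcal F.$$
\end{lem}

\begin{proof}
Let $R\subset\Kb$ be the set of roots of the nonzero members of $\mathcal F$; it
is finite and contains $0$. If $\xi\in R$, take $\alpha=\xi$. Otherwise choose
$\alpha'\in R$ with $v(\xi-\alpha')$ maximal, and let
$B=\{z:v(z-\xi)\ge v(\alpha'-\xi)\}$. By Lemma \ref{ball}, some nonzero member of
$\mathcal F$ has a unique root $\alpha$ in $B$. The ball is stable under
$\Aut(\Kb/K)$, so $\alpha\in K$.

Put $\delta=\xi-\alpha$. For every $\rho\in R$ we have $v(\xi-\rho)\le v(\delta)$,
whence
$$v(\xi-\rho)=\min\{v(\delta),v(\alpha-\rho)\}.$$
If $g=c\prod(x-\rho)$ is a nonzero member of $\mathcal F$, then
$g(\alpha+\delta T)=c\prod(\delta T+\alpha-\rho)$. By Gauss' lemma the least
value of a coefficient of this polynomial is
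$v(c)+\sum v(\xi-\rho)=v(g(\xi))$.
\end{proof}

\subsection{Counting roots with given initial forms}
We remain in Situation \ref{situation}. The next lemma compares elements of $\Kb$
and $\Lb$, although these two fields have not been matched.

\begin{lem}\label{count}
Let $\Phi\in K[u_0,\ldots,u_k]$ and $\Psi\in L[u_0,\ldots,u_k]$ be nonzero forms
whose corresponding coefficients have the same initial forms. Suppose that
$$\Phi=c\prod_{\nu=1}^e\Big(u_0+\sum_{i=1}^k\alpha_{i\nu}u_i\Big),\qquad
\Psi=c'\prod_{\nu=1}^e\Big(u_0+\sum_{i=1}^k\beta_{i\nu}u_i\Big)$$
with $\alpha_{i\nu}\in\Kb$ and $\beta_{i\nu}\in\Lb$. Then for all
$r_1,\ldots,r_k\in\RV$,
$$\#\{\nu:\rv\alpha_{i\nu}=r_i\text{ for all }i\}
=\#\{\nu:\rv\beta_{i\nu}=r_i\text{ for all }i\}.$$
\end{lem}

\begin{proof}
For $1\le i\le k$ choose $\mu_i\in K^*$ and $\mu_i'\in L^*$ with the same initial
form, as follows. If $r_i\ne0$, this initial form is $r_i^{-1}$. If $r_i=0$, take
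its degree so negative that all nonzero elements among the
$\mu_i\alpha_{i\nu}$ and $\mu_i'\beta_{i\nu}$ have negative value. This is
possible since the value group of $K$ is cofinal in that of $\Kb$, and likewise
for $L$.

Substitute $\mu_iu_i$ for $u_i$ in $\Phi$, divide by a coefficient of least
value, and reduce to the residue field. Do the same with $\Psi$, using the
$\mu_i'$ and the coefficient of the same monomial. By hypothesis, both procedures
give the same polynomial $\overline\Phi$.

By Gauss' lemma, $\overline\Phi$ is a scalar multiple of the product of the
normalized reductions of the linear forms
$u_0+\sum_i\mu_i\alpha_{i\nu}u_i$. The $\nu$-th of these reductions is
proportional to
$$\Lambda=u_0+\sum_{r_i\ne0}u_i$$
if and only if every $\mu_i\alpha_{i\nu}$ is integral, with residue $1$ when
$r_i\ne0$ and residue $0$ when $r_i=0$. By the choice of the $\mu_i$, this says
exactly that $\rv\alpha_{i\nu}=r_i$ for all $i$. So the left side of the
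asserted equality is the multiplicity of $\Lambda$ as a factor of
$\overline\Phi$, a number which does not change under field extension. The same
is true of the right side.
\end{proof}

We also use an elementary fact about marginals.

\begin{lem}\label{marginal}
Two multisets of $e$ elements in a finite product of sets $\prod_iS_i$ are
equal, provided they have the same images in all products of at most $k$ of the
factors, and $2^k>e$.
\end{lem}

\begin{proof}
Let $\phi$ be a nonzero, finitely supported, integer valued function on
$\prod S_i$ whose direct image in every product of at most $k$ factors is zero.
We show by induction on $k$ that its support has at least $2^{k+1}$ elements.
The sum of the values of $\phi$ is zero, so the support has at least two
elements; this settles $k=0$. For $k>0$, choose a coordinate which takes two
different values on the support. The restrictions of $\phi$ to the two
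corresponding slices are nonzero and satisfy the hypothesis for $k-1$, so each
has at least $2^k$ points in its support.

The difference of our two multisets is supported on at most $2e<2^{k+1}$ points.
Hence it is zero.
\end{proof}

\subsection{The projection}
We now prove Proposition \ref{projection}. Write $x=x_j$; all derivatives are
taken with respect to $x$.

\subsubsection{Construction}
Let
$$Q=\{f^{(i)}:\ f\in P\cup\{x\},\ 0\le i\le D\}.$$
For $f\in Q$ and $1\le e\le D$, let $f_{\le e}$ be the sum of the terms of $f$ of
degree at most $e$ in $x$. Consider all choices of $f,g\in Q$, of $e$, and of a
$k$-tuple $(g_1,\ldots,g_k)$ taken, with repetitions allowed, from the list
$$f^{(1)},\ \ldots,\ f^{(D)},\ g.$$
For each choice, form the resultant
$$\operatorname{Res}_x\Big(f_{\le e},\ u_0+\sum_{i=1}^ku_ig_i\Big)
\ \in\ \Z[x_1,\ldots,x_{j-1}][u_0,\ldots,u_k],$$
by which we mean the Sylvester determinant for the formal degrees $e$ and $D$.
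It is a form of degree $e$ in the $u_i$.

We let $P'$ consist of the coefficients of all these forms, together with the
coefficients of the members of $Q$ as polynomials in $x$.

\subsubsection{Estimates}
The set $Q$ has at most $(s+1)(D+1)$ members, each of norm at most $D!\,2^h$. A
Sylvester matrix has at most $2D$ rows, and its entries have degree at most $D$
in $x_1,\ldots,x_{j-1}$. The norms of the entries of a row add up to at most
$$(k+1)\,D!\,2^h\le(D+1)!\,2^h\le2^{h+D^2},$$
and the norm of a determinant is at most the product of these row sums. This
gives {\bf i}.

There are at most $(\#Q)^2D(D+1)^k$ resultants, each with at most $(D+1)^k$
coefficients, and at most $(D+1)\#Q$ further members of $P'$. This gives
{\bf ii}.

\subsubsection{Moving a rational root}\label{moveroot}
Let $a$ and $b$ agree on $P'$. For $g\in Q$ write $g_a=g(a,x)\in K[x]$ and
$g_b=g(b,x)\in L[x]$. We claim:

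{\it Let $f\in Q$ with $f_a\ne0$, and let $\alpha\in K$ be a root of $f_a$. There
is $\beta\in L$ such that $\rv g_b(\beta)=\rv g_a(\alpha)$ for every $g\in Q$.}

Corresponding coefficients of $f_a$ and $f_b$ vanish together, so these
polynomials have the same degree $e\ge1$. With this $e$, each of the resultants
above specializes at $a$ to
$$c^D\prod_{f_a(\rho)=0}\Big(u_0+\sum_{i=1}^ku_i\,g_i(a,\rho)\Big),$$
where $c\ne0$ is the leading coefficient of $f_a$ and roots are counted with
multiplicity. The same holds at $b$. Hence Lemma \ref{count} applies to the two
specializations.

For $z$ in $\Kb$ or $\Lb$, put $[z]=\rv(z)$ if this lies in $\RV$, and
$[z]=\ast$ otherwise, where $\ast$ is a new symbol. Fix $g\in Q$. To a root
$\rho$ of $f_a$ attach the vector
$$\big([f_a^{(1)}(\rho)],\ldots,[f_a^{(D)}(\rho)],[g_a(\rho)]\big)
\ \in\ (\RV\cup\{\ast\})^{D+1},$$
and treat the roots of $f_b$ in the same way. We get two multisets of $e$
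vectors.

Prescribe values in at most $k$ positions. If none of the values is $\ast$, the
two multisets contain equally many vectors with those values, by Lemma
\ref{count}. The same follows in general by induction on the number of $\ast$'s:
the count with $\ast$ in a given position is the count with that position left
free, minus the sum of the counts with an element of $\RV$ there. Since
$2^k>D\ge e$, Lemma \ref{marginal} shows that the two multisets are equal.

The vector of $\alpha$ contains no $\ast$, because $\alpha\in K$. So $f_b$ has a
root $\beta\in\Lb$ with
$$\rv f_b^{(i)}(\beta)=\rv f_a^{(i)}(\alpha)\quad(1\le i\le D),\qquad
\rv g_b(\beta)=\rv g_a(\alpha).$$
By Lemma \ref{thom}, applied over $L$, the first $D$ equations imply that $\beta$
does not depend on $g$, and that $\beta\in L$. The claim follows.

\subsubsection{Moving a rational point}\label{movepoint}
Let $\xi\in K$. Choose $\alpha$ by Lemma \ref{nearest} for the family
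$\{g_a:g\in Q\}$, and choose $\beta$ by \ref{moveroot}. Let $\eta\in L$ be any
element with
$$\rv(\eta-\beta)=\rv(\xi-\alpha).$$
For $g\in Q$ compare the two expansions
$$g_a(\xi)=\sum_{i=0}^D\frac{g_a^{(i)}(\alpha)}{i!}(\xi-\alpha)^i,\qquad
g_b(\eta)=\sum_{i=0}^D\frac{g_b^{(i)}(\beta)}{i!}(\eta-\beta)^i.$$
Each $g^{(i)}$ lies in $Q\cup\{0\}$ and each $i!$ is a unit, so corresponding
terms have the same initial form. If all terms vanish, so do both sums.
Otherwise, by Lemma \ref{nearest} and $(*)$, the initial forms of the terms of
least value have a nonzero sum, namely $\rv g_a(\xi)$. Applying $(*)$ in $L$, we
find that this sum is also $\rv g_b(\eta)$.

Thus $(a,\xi)$ and $(b,\eta)$ agree on $Q$, which contains $P$. This proves
{\bf iii}, and with it Proposition \ref{projection} and Theorem
\ref{main}\,{\bf a}. \qed

\subsection{Measures}
Assume that $K$ and $L$ are local fields. Then $\RV$ is countable, and the fibers
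of $\rv$ are Borel sets.

Keep the notation of \ref{movepoint}. We first show that corresponding fibers of
the two maps
$$\chi_a:K\to\RV^Q,\quad\xi\mapsto(\rv g_a(\xi))_{g\in Q},
\qquad\text{and}\qquad\chi_b:L\to\RV^Q$$
have the same measure. Let $\xi$, $\alpha$, $\beta$ be as in \ref{movepoint}. If
$\xi'\ne\xi$ and $v(\xi'-\xi)\le v(\alpha-\xi)$, then Lemma \ref{ball}, with
$y=\xi$ and $\delta=\xi'-\xi$, shows that $\chi_a(\xi')\ne\chi_a(\xi)$. Hence the
fiber of $\chi_a$ through $\xi$ is contained in
$$\{\xi'\in K:\rv(\xi'-\alpha)=\rv(\xi-\alpha)\}.$$
By \ref{movepoint}, the corresponding fiber of $\chi_b$ contains
$$\{\eta\in L:\rv(\eta-\beta)=\rv(\xi-\alpha)\}.$$
These two sets are either points or balls of the same radius, so they have the
same measure. This gives one inequality, and the other follows by symmetry.

Now return to the sets $P_j$ of \ref{reduction}, and let $T_j$ be the map on
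$K^j$, or on $L^j$, recording the initial forms of all members of
$P_0\cup\cdots\cup P_j$. A fiber of $T_j$ lies over a fiber of $T_{j-1}$. Apply
the previous paragraph to the pairs $(K,K)$, $(L,L)$ and $(K,L)$. It shows that
the measure of the slices of the former fiber is constant along the latter, and
is the same for the two fields. By Fubini's theorem and induction on $j$,
corresponding fibers of $T_j$ have the same measure.

By \ref{transfer}, applied to the same three pairs, the sets in Theorem
\ref{main}\,{\bf b} are unions of fibers of $T_m$, and corresponding nonempty
fibers are either both included or both excluded. Summing over the fibers proves
{\bf b}. \qed

\subsection{Conclusion of proof}
Suppose that $n\ge8$ and that $s,d,h\le n$ in Theorem \ref{main}. Then
$\log_22d\le n/2$, so
$$\log_2\log_2M\le\log_2n+2^n\log_2(n+1)+\tfrac34n^24^n\le n^24^n\le8^n.$$
In other words,
\begin{equation}\label{simple}
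M\le2^{2^{2^{3n}}}.
\end{equation}

\subsubsection{The upper bound}
A sentence of length at most $\ell$ can be put in prenex form with $\ell$ field
variables, after renaming variables and adding dummy ones. It is then built on
at most $\ell$ polynomials, of degree at most $\ell$ and norm at most $2^\ell$.
By Theorem \ref{main} every exceptional prime divides $M$, so their product is
bounded by (\ref{simple}) with $n=\ell$.

\subsubsection{The lower bound}
Let $\iota_0(x,c)$ be the formula $(x=0\vee x=1)\wedge c=1+1$, and let
$\iota_{k+1}(x,c)$ be
$$\exists y\,\exists z\,\exists e\ \Big(x=y+ez\ \wedge\ c=e\cdot e\ \wedge\
\forall w\,\big((w=y\vee w=z)\to\iota_k(w,e)\big)\Big),$$
with new bound variables at each step. The length of $\iota_k$ is $O(k)$. By
induction, $\iota_k(x,c)$ holds in a field exactly when $c=2^{2^k}$ and $x$ is
the image of an integer $i$ with $0\le i<2^{2^k}$. Hence the sentence
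$$\exists x\,\exists c\ \big(\iota_k(x,c)\wedge x+1=0\big)$$
says that the characteristic is positive and at most $2^{2^k}$. Its exceptional
primes are all the primes up to $2^{2^k}$. By Chebyshev's estimate, the logarithm
of their product is at least a positive constant times $2^{2^k}$. Theorem
\ref{sharp} is proved. \qed

\subsubsection{Forms of degree $d$}
It suffices to treat forms in exactly $d^2+1$ variables. These have
$N=\binom{d^2+d}{d}$ coefficients. The sentence saying that every such form has a
nontrivial zero has $n=N+d^2+1\ge20$ field variables, and is built on the
universal form and the $d^2+1$ coordinates. The universal form has degree $d+1$
and norm $N$, so (\ref{simple}) applies. With $\mathrm e$ the base of natural
logarithms, we have for $d\ge2$
$$3n\le6N\le6\big(\mathrm e(d+1)\big)^d\le6\big(\tfrac32\mathrm ed\big)^d
\le(10d)^d.$$
Thus a prime $p$ as in Corollary \ref{artin} does not divide $M$. If $K$ has
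residue field $\F_q$, the sentence holds in $\F_q((t))$ by Theorem \ref{lang},
and therefore in $K$ by Theorem \ref{main}. \qed

\begin{rem}\label{fermat}
Let $\rho_0(x,y)$ be $y=x\cdot x$, and let $\rho_{k+1}(x,y)$ be
$$\exists z\,\forall u\,\forall w\
\Big(\big((u=x\wedge w=z)\vee(u=z\wedge w=y)\big)\to\rho_k(u,w)\Big).$$
Then $\rho_k(x,y)$ says that $y=x^{2^{2^k}}$. The sentence $\rho_k(1+1,-1)$ has
length $O(k)$, and its exceptional primes are the prime factors of the Fermat
number $F=2^{2^{2^k}}+1$. A doubly exponential upper bound in \ref{largest} would
therefore force every prime factor of $F$ to be at most
$\exp\big((\log\log F)^{C}\big)$, for some constant $C$ and all large $k$. This
seems very unlikely, but we cannot rule it out.
\end{rem}

\end{document}
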